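\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\newtheorem{nota}[prop]{Notation}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bF{{\mathbb F}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bZ{{\mathbb Z}}
\def\cD{{\mathcal D}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cY{{\mathcal Y}}
\def\Br{\operatorname{Br}}

\title[Multisections of conic bundles]{Exponential bounds for multisections\\ of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

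\begin{document}

\begin{abstract}
Iskovskikh conjectured that a sufficiently general conic bundle over the plane with discriminant of large degree $d$ has no rational multisection. Diller, Ji, and Riedl recently excluded rational multisections of degree $2$. For a very general discriminant, we prove that every rational multisection has degree at least $2^{\lfloor d/12\rfloor}$. The bound holds for all uniruled multisections, and for these we show that exponential growth is the correct order. We also prove that every multisection of degree less than $2^{\lfloor d/20\rfloor}$ is of general type, and we give a similar result in all dimensions. The proof uses a degeneration in which the singular fibers gather into four or five clusters.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central problem in birational geometry is to decide whether every rationally connected complex variety is unirational. The classical candidates for a counterexample are conic bundles over $\bP^2$ whose discriminant curve has large degree $d$. They are irrational for $d \geq 6$ by \cite{Bea77a}, and they are unirational for $d \leq 8$ as a consequence of \cite{KM17}.

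By a criterion of Enriques, such a threefold is unirational if and only if it contains a rational surface dominating the base. So one would like to know which surfaces can dominate the base with a given degree. In this paper we show that they are all of general type until the degree is exponentially large in $d$.

\subsection{Conic bundles and multisections}

We work over $\bC$ unless another field is specified. A \emph{standard conic bundle} $\pi : X \to \bP^2$ is a flat morphism of relative Picard rank $1$ from a smooth projective threefold whose fibers are plane conics. Its \emph{discriminant} $\Delta \subset \bP^2$ is the curve parametrizing singular fibers.

\begin{defi}
A \emph{multisection} of $\pi$ is an integral surface $Y \subset X$ which dominates $\bP^2$. Its \emph{degree} is $[\bC(Y) : \bC(\bP^2)]$. We allow $Y$ to have arbitrary singularities, and its Kodaira dimension is that of a smooth projective model.
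\end{defi}

In these terms, Iskovskikh's conjecture reads as follows (see \cite{DJR26}).

\begin{conj}[Iskovskikh]
\label{conj:isk}
If $\Delta$ is very general of sufficiently large degree, then $\pi$ has no rational multisection.
\end{conj}

It is natural to approach this one degree at a time.

\begin{ques}
\label{ques:main}
Fix $N$. If $\Delta$ is very general of sufficiently large degree, does every rational multisection have degree greater than $N$?
\end{ques}

Even for fixed $N$, the rational surfaces of degree $N$ over $\bP^2$ form infinitely many families, and their branch curves have unbounded degree. Multisections always have even degree, so the first case is $N=2$. It was settled for $d \geq 18$ by Diller, Ji, and Riedl \cite{DJR26}. We are not aware of a result in the literature for any $N \geq 4$.

\subsection{Main results}

We answer Question~\ref{ques:main} for every $N$. We also determine the order of growth of the least degree of a uniruled multisection.

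\begin{theo}
\label{theo:main}
Let $\pi : X \to \bP^2$ be a standard conic bundle whose discriminant is a very general curve of degree $d \geq 3$.
\begin{enumerate}
\item Every uniruled multisection has degree at least $2^{\lfloor d/12 \rfloor}$.
\item Every multisection of degree less than $2^{\lfloor d/20 \rfloor}$ is of general type.
\item There is a uniruled multisection of degree at most $2^{d-1}$.
\end{enumerate}
\end{theo}

Here it is enough that $\Delta$ has an equation whose coefficients are algebraically independent over $\bQ$. Part (3) is an elementary application of Tsen's theorem. It shows that (1) and (2) are optimal up to the constants in the exponents. Part (1) gives at once:

\begin{coro}
\label{coro:main}
In the setting of Theorem~\ref{theo:main}, if $d \geq 12(\lfloor \log_2 N\rfloor + 1)$, then $\pi$ has no rational multisection of degree at most $N$.
\end{coro}

The method also applies over a base of any dimension.

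\begin{theo}
\label{theo:higher}
Let $n \geq 2$ and let $f, g \in \bC[x_1, \dots, x_n]$ be very general polynomials of degree $d$. Let $L$ be a finite extension of $\bC(x_1, \dots, x_n)$ of degree $N$ over which the conic
\[
y_0^2 = f y_1^2 + g y_2^2
\]
has a point.
\begin{enumerate}
\item If $L$ has Kodaira dimension $-\infty$, then $N \geq 2^{2q-1}$ with $q = \lfloor d/(4n+4) \rfloor$.
\item If $L$ is not of general type, then $N \geq 2^{2q-1}$ with $q = \lfloor d/(5n+10) \rfloor$.
\end{enumerate}
\end{theo}

\begin{rema}
We do not prove Conjecture~\ref{conj:isk}. Our argument treats rational surfaces and irrational ruled surfaces alike, and Theorem~\ref{theo:main}(3) shows that no argument with this feature can exclude all degrees.
\end{rema}

\subsection{Related works}

\subsubsection*{Multisections of conic bundles}
The closest earlier work is \cite{DJR26}. A variant of our proof recovers its range $d \geq 18$ for degree $2$ and extends it to uniruled multisections (Remark~\ref{rema:18}). Double sections were also used by Koll\'ar \cite{Kol17} to construct conic bundles which are not birational to numerical Calabi--Yau pairs.

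\subsubsection*{Conic bundles over henselian fields}
Yanchevski\u{\i} \cite{Yan85} proved that a conic bundle over the projective line over a henselian field of characteristic $0$ is unirational once it has a smooth rational point. Thus a valuation cannot rule out rational multisections of such a bundle altogether. Section~\ref{sec:covers} shows that it can still force their degree to be large.

\subsubsection*{Degeneration methods}
Ruledness is preserved under specialization by a theorem of Matsusaka \cite{Mat68}, and Koll\'ar \cite{Kol95} turned this into a method for studying very general varieties. We apply this idea to the multisection. To handle all Kodaira dimensions at once, we use Takayama's semicontinuity theorem for plurigenera \cite{Tak07} in place of Matsusaka's theorem. To pass between nodal and smooth discriminants we use admissible double covers, which go back to Beauville \cite{Bea77b}, and his computation of the monodromy of plane curves \cite{Bea86}.

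\subsection{The plan of the paper}

In Section~\ref{sec:splitting} we translate the problem into one about splitting fields of Brauer classes and prove a specialization lemma. Section~\ref{sec:covers} contains the main estimate: a cover of the line of genus at most $1$ has too little ramification to be ramified on every sheet over each of several clusters of points. In Section~\ref{sec:graphs} we construct Brauer classes for which an unramified sheet over a cluster must be defined over a field of exponentially large degree, and we prove Theorem~\ref{theo:higher}. In Section~\ref{sec:plane} we smooth the discriminant and prove Theorem~\ref{theo:main}.

\section{Splitting fields and specialization}
\label{sec:splitting}

All fields in this paper have characteristic $0$.

\subsection{Residues}

We write $(a,b) \in \Br(K)[2]$ for the class of the quaternion algebra attached to $a, b \in K^\times$. This symbol is symmetric and bimultiplicative. A conic over $K$ has a point over an extension $L$ if and only if $L$ \emph{splits} its Brauer class, i.e., the class vanishes in $\Br(L)$. We use the following standard facts, for which we refer to \cite{CTS21}.

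\begin{enumerate}
\item[(B1)] Let $R$ be a discrete valuation ring with fraction field $K$, valuation $v$, and residue field $k$ of characteristic $0$. There is an exact sequence
\[
0 \longrightarrow \Br(R)[2] \longrightarrow \Br(K)[2] \stackrel{\partial}{\longrightarrow} k^\times/k^{\times 2},
\]
and the residue $\partial(a,b)$ is the class of $(-1)^{v(a)v(b)} a^{v(b)} b^{-v(a)}$. Under an extension of discrete valuation rings with ramification index $e$, the residue is replaced by its $e$-th power.
\item[(B2)] On a regular integral noetherian $\bQ$-scheme of dimension at most $2$, a $2$-torsion Brauer class of the function field with trivial residues along all prime divisors extends to the whole scheme.
\item[(B3)] We have $\Br(\bP^2_{\bC}) = 0$ and $\Br(\bA^1_k) = \Br(k)$. If $k$ is the function field of a complex curve, then $\Br(k) = 0$ by Tsen's theorem.
\end{enumerate}

\subsection{Splitting degrees}

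For a function field $L$ over an algebraically closed field, $\kappa(L)$ denotes the Kodaira dimension of a smooth projective model. If this model is uniruled then $\kappa(L) = -\infty$.

\begin{defi}
Let $K$ be a function field of dimension $n$ over an algebraically closed field, and let $\alpha \in \Br(K)[2]$. We set
\begin{align*}
\mu(\alpha) &= \inf \{ [L:K] \mid L \text{ splits } \alpha \text{ and } \kappa(L) = -\infty \}, \\
\nu(\alpha) &= \inf \{ [L:K] \mid L \text{ splits } \alpha \text{ and } \kappa(L) < n \},
\end{align*}
where $L$ runs over the finite extensions of $K$.
\end{defi}

\begin{nota}
A finite collection of polynomials of prescribed degrees is \emph{generic} if the coefficients of all of its members, taken together, are algebraically independent over $\bQ$. Here we count all monomials up to the prescribed degree, or all monomials of that degree in the case of forms. A plane curve is generic if it has a generic equation.
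\end{nota}

\begin{rema}
\label{rema:iso}
Let $\Omega \supset \overline{\bQ}$ be an algebraically closed field of the same cardinality as $\bC$. Given generic collections of the same degrees over $\Omega$ and over $\bC$, there is an isomorphism $\Omega \cong \bC$ over $\overline{\bQ}$ taking one to the other. The invariants $\mu$ and $\nu$ are unchanged by such an isomorphism. We will use this for $\overline{\bC(t)}$ and for the field of complex Puiseux series.
\end{rema}

\subsection{Specialization}

Write $P_i(V)$ for the $i$-th plurigenus of a smooth projective model of a variety $V$.

\begin{theo}[{\cite[Theorem 1.2]{Tak07}}]
\label{theo:takayama}
Let $\cY \to T$ be a projective surjective morphism with connected fibers from a normal complex variety to a smooth curve, and let $V$ be an irreducible component of a fiber, with its reduced structure. Then for every $i \geq 1$ we have $P_i(V) \leq P_i(\cY_t)$ for general $t \in T$.
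\end{theo}

\begin{lemm}
\label{lemm:specialization}
Let $T$ be a smooth complex curve with a point $0$. Let $\cS \to T$ be a smooth quasi-projective morphism with geometrically integral fibers, and let $\xi$ be the generic point of $\cS_0$. For $\alpha \in \Br(\cO_{\cS, \xi})[2]$, denote by $\alpha_0$ and $\overline{\alpha}$ the induced classes over the function fields of $\cS_0$ and of the geometric generic fiber. Then
\[
\mu(\overline{\alpha}) \geq \mu(\alpha_0) \qquad \text{and} \qquad \nu(\overline{\alpha}) \geq \nu(\alpha_0).
\]
\end{lemm}

\begin{proof}
Let $\overline{L}$ be a splitting field of $\overline{\alpha}$ of degree $N$. Replacing $T$ by a finite cover and $0$ by a point above it changes neither $\alpha_0$ nor $\overline{\alpha}$. So we may assume that $\overline{L} = L \otimes_{\bC(T)} \overline{\bC(T)}$, where $L$ is an extension of $\bC(\cS)$ of degree $N$ which splits $\alpha$.

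Choose a projective compactification of $\cS$ over $T$ and let $\cY$ be its normalization in $L$. The fibers of $\cY \to T$ are connected, since $\bC(T)$ is algebraically closed in $L$. Let $y \in \cY$ be a point above $\xi$. It is the generic point of a component $V$ of $\cY_0$, and $[\bC(V) : \bC(\cS_0)] \leq N$.

The pullback of $\alpha$ to the discrete valuation ring $\cO_{\cY, y}$ vanishes in $\Br(L)$, so it is zero by (B1). Hence $\bC(V)$ splits $\alpha_0$. By Theorem~\ref{theo:takayama} we have $\kappa(\bC(V)) \leq \kappa(\overline{L})$, which proves both inequalities.
\end{proof}

\section{Covers of the line over a Puiseux field}
\label{sec:covers}

For a field $k$, not necessarily algebraically closed, we write
\[
k\{\!\{s\}\!\} = \bigcup_{e \geq 1} k(\!(s^{1/e})\!).
\]
The essential point in the next statement is that the field $k'$ does not depend on $c$.

\begin{prop}
\label{prop:sheet}
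Let $Y$ be a smooth projective curve over $k\{\!\{s\}\!\}$, possibly disconnected, and let $\varphi : Y \to \bP^1$ be a finite morphism of degree $N$. Let $b_1, \dots, b_m \in k$ be distinct, and assume that
\begin{equation}
\label{eq:budget}
(m-4)N + 4\chi(\cO_Y) > 0.
\end{equation}
Then there are an index $j$ and a field extension $k'/k$ of degree at most $N$ with the following property. For every $c \in k[\![s]\!]$ with constant term $b_j$, there is a closed point of $Y$ above $c$ at which $\varphi$ is \'etale and whose residue field is $k'\{\!\{s\}\!\}$.
\end{prop}

\begin{proof}
We divide the argument into three steps.

\smallskip
\noindent
{\bf Step 1: An integral model.}
The pair $(Y, \varphi)$ is defined over the fraction field of $O = k[\![s^{1/e}]\!]$ for some $e$. Let $\Phi : \cY \to \bP^1_O$ be the normalization of $\bP^1_O$ in this curve. Multiply $e$ by a common multiple of the multiplicities of the components of the special fiber, and normalize again. By Abhyankar's lemma the special fiber is now generically reduced. As $k$ has characteristic $0$, it is generically \'etale over $\bP^1_k$.

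The sheaf $\mathcal A = \Phi_* \cO_{\cY}$ is reflexive on a regular scheme of dimension $2$. Hence it is locally free of rank $N$. By Riemann--Roch it has degree $\chi(\cO_Y) - N$ on the generic fiber, and therefore also on the special fiber.

\smallskip
\noindent
{\bf Step 2: Counting ramification on the special fiber.}
The determinant of the trace form of $\mathcal A$ is a section of $(\det \mathcal A)^{-2}$. Its restriction $D$ to $\bP^1_k$ is non-zero by Step 1, so $D$ has $2N - 2\chi(\cO_Y)$ zeros counted with multiplicity.

Let $A_j$ be the fiber of $\mathcal A$ at $b_j \in \bP^1(k)$. This is a $k$-algebra of dimension $N$, and its nilradical lies in the kernel of the trace form. The determinant of a matrix over a discrete valuation ring vanishes to order at least the corank of its reduction. Thus
\[
\operatorname{ord}_{b_j} D \geq N - \dim_k (A_j)_{\mathrm{red}}.
\]
If no local factor of $A_j$ is a field, then each factor has length at least $2$, so $\dim_k (A_j)_{\mathrm{red}} \leq N/2$. If this happened for all $j$, we would obtain
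\[
mN/2 \leq 2N - 2\chi(\cO_Y),
\]
contrary to \eqref{eq:budget}. So some $A_j$ has a direct factor $k'$ which is a field. Clearly $[k':k] \leq N$.

\smallskip
\noindent
{\bf Step 3: Lifting.}
Let $c \in k[\![s]\!]$ have constant term $b_j$, and view $c$ as a section of $\bP^1_O$. Then $c^*\mathcal A$ is a finite free $O$-algebra with reduction $A_j$. Since $O$ is complete, $c^*\mathcal A$ has a direct factor with reduction $k'$. This factor is \'etale over $O$, so it is isomorphic to $k'[\![s^{1/e}]\!]$. It follows that the scheme $\varphi^{-1}(c)$ has a connected component $\operatorname{Spec} k'\{\!\{s\}\!\}$. This is the required point.
\end{proof}

\section{Brauer classes attached to graphs}
\label{sec:graphs}

\subsection{The set-up}

Fix $n \geq 2$. To treat $\mu$ and $\nu$ together, we let $(\lambda, m, \delta)$ be one of the two triples
\begin{equation}
\label{eq:cases}
(\mu,\ 4,\ n+1) \qquad \text{or} \qquad (\nu,\ 5,\ n+2).
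\end{equation}
Put $F = 1 + x_1^\delta + \dots + x_n^\delta$ and $Z = \{F = 0\} \subset \bA^n$. The closure of $Z$ in $\bP^n$ is a smooth hypersurface of degree $\delta$ defined over $\bQ$. Its Kodaira dimension is $0$ in the first case and $n-1$ in the second.

\begin{defi}
A \emph{clustered graph of size $\ell \geq 1$} is a finite simple graph $\Gamma$ with a partition of its vertices into sets $I_1, \dots, I_m$ of cardinality $\ell$, each of which induces a connected subgraph. We call $\Gamma$ \emph{odd} if for every $j$ there is $j' \neq j$ such that the number of edges between $I_j$ and $I_{j'}$ is odd. We set $r(\Gamma) = \ell$ if $\Gamma$ is odd, and $r(\Gamma) = \ell - 1$ otherwise.

Given non-zero elements $h_u$ of a field $K$, indexed by the vertices of $\Gamma$, we define
\[
\alpha_\Gamma(h_u) = \sum_{\{u,v\} \text{ an edge of } \Gamma} (h_u, h_v) \in \Br(K)[2].
\]
\end{defi}

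The goal of this section is the following bound.

\begin{theo}
\label{theo:graph}
Let $\Gamma$ be a clustered graph, and let $(f_u)$ be a generic collection of polynomials of degree $\delta$ in $\bC[x_1, \dots, x_n]$ indexed by its vertices. Then the class $\alpha_\Gamma(f_u)$ over $\bC(x_1, \dots, x_n)$ satisfies
\[
\lambda(\alpha_\Gamma(f_u)) \geq 2^{r(\Gamma)}.
\]
\end{theo}

We will degenerate $\bA^n$ to $Z \times \bA^1$. Since $\kappa(Z) \geq 0$, a cover of $Z \times \bA^1$ of small Kodaira dimension must have fibers of small genus over $Z$. This is what allows us to use Proposition~\ref{prop:sheet}.

\subsection{The case of a ruled base}

Let $w$ be the coordinate on $\bA^1$.

\begin{prop}
\label{prop:ruled}
Let $\Gamma$ be a clustered graph and let $(g_u)$ be a generic collection of polynomials of degree $\delta$, viewed as functions on $Z$. Then the class $\alpha = \alpha_\Gamma(w - g_u)$ over $\bC(Z)(w)$ satisfies $\lambda(\alpha) \geq 2^{r(\Gamma)}$.
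\end{prop}

\begin{proof}
Write $j(u)$ for the index of the cluster containing the vertex $u$, and write $u \sim v$ if $u$ and $v$ are adjacent.

\smallskip
\noindent
{\bf Step 1: Forming clusters.}
Choose complex polynomials $b_1, \dots, b_m$ and $(\gamma_u)$ of degree $\delta$ which together form a generic collection. Then $(b_{j(u)} + s\gamma_u)$ is a generic collection over $\Omega = \bC\{\!\{s\}\!\}$. By Remark~\ref{rema:iso} we may replace the ground field by $\Omega$ and assume that
\[
g_u = b_{j(u)} + s \gamma_u.
\]
Set $k = \bC(Z)$. We have an inclusion $\Omega(Z) \subset k\{\!\{s\}\!\}$, under which $g_u$ becomes an element of $k[\![s]\!]$ with constant term $b_{j(u)}$.

Consider the differences
\begin{equation}
\label{eq:differences}
\gamma_u - \gamma_v \quad (u \neq v), \qquad b_j - b_{j'} \quad (j \neq j'),
\end{equation}
taking one for each unordered pair. Any two of them form a generic collection. By Bertini's theorem, their zero divisors on $Z$ are non-empty and reduced, and no two have a common component. Hence the functions \eqref{eq:differences} are non-zero and are linearly independent in the $\bF_2$-vector space $k^\times/k^{\times 2}$. Signs play no role because $-1$ is a square.

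\smallskip
\noindent
{\bf Step 2: The genus of a splitting curve.}
Let $L$ be a splitting field of $\alpha$ of degree $N$ over $\Omega(Z)(w)$. Assume that $\kappa(L) = -\infty$ if $\lambda = \mu$, and that $\kappa(L) < n$ if $\lambda = \nu$. Let $Y$ be the smooth projective curve over $\Omega(Z)$ with function field $L$. The function $w$ defines $\varphi : Y \to \bP^1$ of degree $N$.

Let $E$ be the algebraic closure of $\Omega(Z)$ in $L$, and let $C$ be a geometric component of $Y$. All such components have the same genus. Viehweg's addition theorem for fibrations in curves \cite{Vie77} gives the first inequality in
\[
\kappa(L) \geq \kappa(C) + \kappa(E) \geq \kappa(C) + \kappa(\Omega(Z)),
\]
and the second holds because $E/\Omega(Z)$ is finite. If $\lambda = \mu$, we conclude that $C$ has genus $0$, so $\chi(\cO_Y) \geq 1$. If $\lambda = \nu$, we conclude that $C$ has genus at most $1$, so $\chi(\cO_Y) \geq 0$. In both cases of \eqref{eq:cases}, the inequality \eqref{eq:budget} holds.

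\smallskip
\noindent
{\bf Step 3: Residues along one cluster.}
Extend scalars to $k\{\!\{s\}\!\}$, and let $j$ and $k'$ be given by Proposition~\ref{prop:sheet}. By (B1), the residue of $\alpha$ at the point $w = g_u$ is the class of
\[
a_u = \prod_{v \sim u} (g_u - g_v).
\]
Let $u \in I_j$. There is a point of $Y$ above $g_u$ at which $\varphi$ is \'etale and whose residue field is $k'\{\!\{s\}\!\}$. The pullback of $\alpha$ to each component of $Y$ vanishes, so (B1) shows that $a_u$ is a square in $k'\{\!\{s\}\!\}$. Therefore the leading coefficient of $a_u$, namely
\[
\bar a_u = \prod_{v \sim u,\ v \in I_j} (\gamma_u - \gamma_v) \prod_{v \sim u,\ v \notin I_j} (b_j - b_{j(v)}) \in k^\times,
\]
is a square in $k'$. This holds for all $u \in I_j$ with the same field $k'$.

\smallskip
\noindent
{\bf Step 4: Independence of the residues.}
Let $J \subset I_j$ be non-empty and suppose that $\prod_{u \in J} \bar a_u$ is a square in $k$. If $J \neq I_j$, then by connectedness there is an edge $\{u,v\}$ with $u \in J$ and $v \in I_j \setminus J$. The factor $\pm(\gamma_u - \gamma_v)$ occurs exactly once in the product, which contradicts Step 1. So $J = I_j$. In this case the exponent of $b_j - b_{j'}$ is the number of edges between $I_j$ and $I_{j'}$, and Step 1 shows that $\Gamma$ is not odd.

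Thus the classes $\bar a_u$ with $u \in I_j$ span a subspace of $k^\times/k^{\times 2}$ of dimension at least $r(\Gamma)$. By Step 3 and Kummer theory,
\[
N \geq [k':k] \geq 2^{r(\Gamma)}. \qedhere
\]
\end{proof}

\subsection{The case of affine space}

\begin{proof}[Proof of Theorem~\ref{theo:graph}]
Let $(g_u)$ be as in Proposition~\ref{prop:ruled}, and consider
\[
\cS = \{ F = tw \} \subset \bA^n \times \bA^1_w \times \bA^1_t.
\]
This is smooth over $\bA^1_t$. Its fiber over $0$ is $Z \times \bA^1$, and its other fibers are isomorphic to $\bA^n$. The functions $w - g_u$ are units at the generic point of $\cS_0$, so Lemma~\ref{lemm:specialization} applies to $\alpha = \alpha_\Gamma(w - g_u)$. Together with Proposition~\ref{prop:ruled}, it gives $\lambda(\overline{\alpha}) \geq 2^{r(\Gamma)}$.

On $\cS$ we have $t(w - g_u) = F - t g_u$, and $t$ is a square in $\overline{\bC(t)}$. Hence $\overline{\alpha} = \alpha_\Gamma(F - t g_u)$. The polynomials $F - tg_u$ form a generic collection over $\overline{\bC(t)}$, so the theorem follows from Remark~\ref{rema:iso}.
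\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:higher}]
We prove the statement whenever $f$ and $g$ form a generic collection. The two parts correspond to the two cases of \eqref{eq:cases}, and in both $q = \lfloor d/(m\delta) \rfloor$. We may assume $q \geq 1$.

Let $\Gamma$ be the complete bipartite graph on two sets $U$ and $V$ of cardinality $mq$. Divide its vertices into $m$ clusters, each containing $q$ vertices of $U$ and $q$ vertices of $V$. This is a clustered graph of size $2q$, so $r(\Gamma) \geq 2q-1$. For $(f_u)$ as in Theorem~\ref{theo:graph}, bimultiplicativity gives
\[
\alpha_\Gamma(f_u) = (f', g'), \qquad \text{where } f' = \prod_{u \in U} f_u \text{ and } g' = \prod_{v \in V} f_v.
\]
Both $f'$ and $g'$ have degree at most $d$. Choose polynomials $f'', g''$ of degree $d$ which, together with the $f_u$, form a generic collection. Apply Lemma~\ref{lemm:specialization} to the class $\alpha = (f' + tf'', g' + tg'')$ on $\bA^n \times \bA^1_t$. We obtain $\lambda(\overline{\alpha}) \geq 2^{2q-1}$. Since $f' + tf''$ and $g' + tg''$ form a generic collection over $\overline{\bC(t)}$, Remark~\ref{rema:iso} shows that $\lambda((f,g)) \geq 2^{2q-1}$.
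\end{proof}

\section{Conic bundles over the plane}
\label{sec:plane}

From now on $n = 2$, so $(\lambda, m, \delta)$ is $(\mu, 4, 3)$ or $(\nu, 5, 4)$.

\subsection{Double covers of the discriminant}

Let $\Delta \subset \bP^2$ be a smooth curve of degree $d$. By \cite[Section 3]{AM72}, for each $\eta \in H^1(\Delta, \bF_2)$ there is a unique class $\alpha_\eta \in \Br(\bC(\bP^2))[2]$ with residue $\eta$ along $\Delta$ and trivial residue along every other curve. The generic fiber of a standard conic bundle with discriminant $\Delta$ has class $\alpha_\eta$, where $\eta \neq 0$ is the double cover parametrizing the components of the singular fibers.

We must treat every non-zero $\eta$, and for this we use monodromy.

\begin{theo}[{\cite{Bea86}}]
\label{theo:monodromy}
Let $d \geq 4$. If $d$ is even, the monodromy group of the family of smooth plane curves of degree $d$ acts on $H^1(\Delta, \bF_2)$ as the full symplectic group. If $d$ is odd, it acts as the full orthogonal group of a quadratic form $Q$ whose polarization is the intersection pairing.
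\end{theo}

By Witt's theorem, the non-zero classes form one orbit if $d$ is even. They form two orbits if $d$ is odd, and these are distinguished by the value of $Q$. The orbits correspond to the connected components of a finite \'etale cover of the space of smooth curves, and these components are defined over $\overline{\bQ}$. So if $\Delta$ is generic, any two classes in one orbit are conjugate under an automorphism of $\bC$ fixing $\overline{\bQ}$ and the coefficients of $\Delta$. Together with Remark~\ref{rema:iso}, this shows that for generic $\Delta$ the number $\lambda(\alpha_\eta)$ depends only on $d$ and the orbit of $\eta$. It may also be computed over $\overline{\bC(t)}$.

\subsection{Smoothing a nodal discriminant}

\begin{prop}
\label{prop:plane}
Let $\Delta$ be a generic plane curve of degree $d$ and let $\eta \in H^1(\Delta, \bF_2)$ be non-zero. Then $\lambda(\alpha_\eta) \geq 2^\ell$, where $\ell = \lfloor d/(m\delta) \rfloor$.
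\end{prop}

\begin{proof}
We may assume $\ell \geq 1$. By the discussion above, it suffices to prove the bound for one generic curve over $\overline{\bC(t)}$ and one class in each non-zero orbit.

\smallskip
\noindent
{\bf Step 1: A nodal discriminant.}
Let $\Gamma$ be the cycle with vertex set $\bZ/m\ell\bZ$, divided into $m$ arcs of $\ell$ consecutive vertices. Two neighboring arcs are joined by exactly one edge, so $\Gamma$ is an odd clustered graph. Let $(f_u)$ be a generic collection of polynomials of degree $\delta$ and put
\[
\beta = \alpha_\Gamma(f_u) = \sum_u (f_u, f_{u+1}).
\]
Theorem~\ref{theo:graph} gives $\lambda(\beta) \geq 2^\ell$.

Let $F_u$ be the homogenization of $f_u$, and let $C_u = \{F_u = 0\}$. By (B1), the residue of $\beta$ along $C_u$ is the class of $F_{u-1}/F_{u+1}$. Its residue along the line at infinity is the class of $\prod_u (F_{u+1}/F_u)^{\delta} = 1$. All other residues are trivial.

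Let $H$ be a general form of degree $d - m\ell\delta \geq 0$, and set
\[
P = H \prod_u F_u, \qquad \Delta_0 = \{P = 0\}.
\]
This is a nodal curve of degree $d$ with smooth components. The residues of $\beta$ define a double cover of each component, which is the split cover on $\{H = 0\}$. At a point of $C_u \cap C_{u+1}$ the covers of both branches are ramified. At every other node the covers of both branches are unramified.

\smallskip
\noindent
{\bf Step 2: Smoothing the double cover.}
Let $G$ be a form of degree $d$ whose coefficients are algebraically independent over the field generated by those of $P$. Let
\[
\cD = \{ P + tG = 0 \} \subset \bP^2 \times \bA^1_t.
\]
Its geometric generic fiber $\overline{\Delta}$ is a generic curve over $\overline{\bC(t)}$. We realize $\overline{\bC(t)}$ as the field of germs of algebraic functions on the ray $t \to 0^+$. This identifies $H^1(\overline{\Delta}, \bF_2)$ with $H^1(\Delta_t, \bF_2)$ for small $t > 0$. It also selects a point above $t=0$, again denoted by $0$, on the smooth model of each finite extension of $\bC(t)$ in $\overline{\bC(t)}$.

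For a component $C$ of $\Delta_0$, let $C^\circ$ be the complement of small open discs around the nodes. Topologically, $\Delta_t$ is obtained from the disjoint union of the surfaces $C^\circ$ by attaching one annulus for each node. By Step 1, the given double covers have the same monodromy along the two boundary circles of each annulus. So they extend to an unramified double cover of $\Delta_t$. We call a class in $H^1(\Delta_t, \bF_2)$ \emph{compatible} if it restricts to the given cover on every $C^\circ$. We have just seen that compatible classes exist. They are non-zero, since the cover of $C_u$ is ramified.

\smallskip
\noindent
{\bf Step 3: Every non-zero orbit contains a compatible class.}
This is clear for even $d$, so assume that $d$ is odd. Let $\eta$ be compatible. The vertices $1$ and $3$ of $\Gamma$ are not adjacent. Choose a node in $C_1 \cap C_3$, and let $\theta \in H^1(\Delta_t, \bF_2)$ be Poincar\'e dual to its vanishing cycle. Then $\theta$ restricts to zero on every $C^\circ$, so $\eta + \theta$ is compatible. The covers are unramified at this node, so $\langle \eta, \theta \rangle = 0$.

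Since $C_1$ and $C_3$ meet in more than one point, the vanishing cycle is non-separating and $\theta \neq 0$. The nodes of a nodal plane curve can be smoothed independently, so the transvection $x \mapsto x + \langle x, \theta \rangle \theta$ belongs to the monodromy group. It therefore preserves $Q$. Applying this to a class $x$ with $\langle x, \theta \rangle = 1$ gives $Q(\theta) = 1$. Hence
\[
Q(\eta + \theta) = Q(\eta) + Q(\theta) + \langle \eta, \theta \rangle = Q(\eta) + 1,
\]
and the two compatible classes $\eta$ and $\eta + \theta$ represent the two non-zero orbits.

\smallskip
\noindent
{\bf Step 4: Spreading out the Brauer class.}
Let $\eta$ be any compatible class, viewed on $\overline{\Delta}$. There is a finite cover $(T, 0) \to (\bA^1, 0)$ such that $\alpha_\eta$ comes from a class $\alpha \in \Br(\bC(\bP^2 \times T))[2]$. After enlarging $T$, we may assume that $\cD_T$ is the only divisor dominating $T$ along which $\alpha$ has non-trivial residue. Let $a \in \bC(\cD_T)^\times$ represent this residue.

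Make one more base change, with ramification index $2$ at $0$. By (B1), the residue of $\alpha$ along $\bP^2 \times \{0\}$ becomes trivial. So $\alpha$ has a restriction $\alpha_0 \in \Br(\bC(\bP^2))[2]$. Moreover, $a$ now has even order along every component of $\Delta_0$.

By purity of the branch locus, the double cover of $\cD_T$ defined by $a$ is \'etale near the smooth locus of $\Delta_0$. Thus its restriction to the copy of $C^\circ$ in a fiber is topologically constant as the fiber tends to $\Delta_0$. Since $\eta$ is compatible, the induced cover of each component $C$ of $\Delta_0$ is the one defined by the residue of $\beta$.

\smallskip
\noindent
{\bf Step 5: Identifying the specialization.}
We claim that $\alpha_0 = \beta$. By (B2) and (B3), it is enough to compare their residues along each integral curve $C \subset \bP^2$. Let $R$ be the local ring of $\bP^2 \times T$ at the generic point of $C \times \{0\}$. It is regular of dimension $2$.

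If $C \not\subset \Delta_0$, then $\alpha \in \Br(R)$ by (B2). So $\alpha_0$ has trivial residue along $C$, and so does $\beta$.

If $C \subset \Delta_0$, let $p \in R$ be an equation of $\cD_T$. Its restriction to $\bP^2 \times \{0\}$ is a uniformizer along $C$. By Step 4, after multiplying $a$ by a square we may assume that it is a unit in $R/(p)$. Lift it to $\tilde a \in R^\times$. The class $\alpha - (\tilde a, p)$ has no residues on $\operatorname{Spec} R$, so it lies in $\Br(R)$ by (B2). Restricting to $\bP^2 \times \{0\}$, we see that the residue of $\alpha_0$ along $C$ is the class of $a|_C$. By Step 4 this is the residue of $\beta$, which proves the claim.

Lemma~\ref{lemm:specialization} now gives $\lambda(\alpha_\eta) \geq \lambda(\beta) \geq 2^\ell$ for every compatible $\eta$. By Step 3, this completes the proof.
\end{proof}

\subsection{Uniruled multisections}

\begin{lemm}
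\label{lemm:upper}
Let $\pi : X \to \bP^2$ be a standard conic bundle with smooth discriminant $\Delta$ of degree $d \geq 3$. Then $\pi$ has a uniruled multisection of degree at most $2^{d-1}$.
\end{lemm}

\begin{proof}
Let $\alpha$ be the class of the generic fiber, and let $a \in \bC(\Delta)^\times$ represent its residue. Project from a point $p \in \Delta$. This writes $\bC(\bP^2) = k(w)$, where $k$ is the function field of the pencil of lines through $p$ and $w$ is a coordinate on the generic line with a pole at $p$. On $\bA^1_k$, the only residue of $\alpha$ is at the closed point defined by $\Delta$. The residue field $E = \bC(\Delta)$ of this point has degree $d-1$ over $k$.

The Weil restriction from $E$ to $k$ of $\operatorname{Spec} E[y]/(y^2 - a)$ is finite \'etale of degree $2^{d-1}$ over $k$. Let $k'$ be the residue field of one of its points. Then $[k':k] \leq 2^{d-1}$, and $a$ is a square in $E \otimes_k k'$. So $\alpha$ has no residues on $\bA^1_{k'}$, and $k'(w)$ splits $\alpha$ by (B2) and (B3).

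A $k'(w)$-point of the generic fiber gives a rational map over $\bP^2$ from a ruled surface to $X$. The closure of its image is a uniruled multisection of degree at most $[k':k]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
A very general plane curve is generic, and the generic fiber of $\pi$ has class $\alpha_\eta$ with $\eta \neq 0$. The function field of any multisection splits $\alpha_\eta$. By Proposition~\ref{prop:plane},
\[
\mu(\alpha_\eta) \geq 2^{\lfloor d/12 \rfloor} \qquad \text{and} \qquad \nu(\alpha_\eta) \geq 2^{\lfloor d/20 \rfloor}.
\]
These inequalities give (1) and (2). Part (3) is Lemma~\ref{lemm:upper}.
\end{proof}

\begin{rema}
\label{rema:18}
If $N \leq 3$ and $\chi(\cO_Y) \geq 1$, then \eqref{eq:budget} holds already for $m = 3$. Hence Proposition~\ref{prop:ruled} and Theorem~\ref{theo:graph} remain true for $(\lambda, m, \delta) = (\mu, 3, 3)$, with $2^{r(\Gamma)}$ replaced by $\min\{4, 2^{r(\Gamma)}\}$. Running the proof of Proposition~\ref{prop:plane} with a hexagon divided into three arcs gives $\mu(\alpha_\eta) \geq 4$ for $d \geq 18$. So there is no uniruled multisection of degree $2$ in this range. For rational multisections this is the theorem of \cite{DJR26}.
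\end{rema}

\end{document}
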